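\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ve}{\varepsilon}
\newcommand{\pc}{\preccurlyeq}
\newcommand{\SF}{\mathscr F}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title[Fifth Moment at Prime Level]{An Asymptotic Formula for the Fifth Moment of Modular $L$-functions of Prime Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix an even weight $k\ge 80$. For every prime $q$ we prove, unconditionally, that
\[
\sum_{f}\omega_f L(\tfrac12,f)^5=P_{10}(\log q)+O\big((\log q)^{9/2+\ve}\big).
\]
Here $f$ runs over the newforms of weight $k$ and level $q$, $\omega_f$ is the harmonic weight, and $P_{10}$ is the polynomial of degree $10$ predicted by Conrey, Farmer, Keating, Rubinstein and Snaith. Earlier unconditional work on the fifth moment in the level aspect gave upper bounds that lose a power of $q$.
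\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Moment Conjecture in the Level Aspect}

Let $H_k(q)$ be the set of normalized newforms of even weight $k$ on $\Gamma_0(q)$, with $k$ fixed and $q$ prime. Define
\[
\mathscr M_n(q)=\sum_{f\in H_k(q)}\omega_fL(\tfrac12,f)^n,\qquad
\omega_f=\frac{\Gamma(k-1)}{(4\pi)^{k-1}\langle f,f\rangle},
\]
so that $\mathscr M_0(q)\to1$. The conjectures of Keating--Snaith \cite{KS} and Conrey--Farmer--Keating--Rubinstein--Snaith \cite{CFKRS} predict that $\mathscr M_n(q)$ is asymptotic to an explicit polynomial in $\log q$ of degree $n(n-1)/2$. Following work of Duke \cite{Du} and Duke--Friedlander--Iwaniec \cite{DFI2}, the case $n=4$ was proved by Kowalski, Michel and VanderKam \cite{KMV} in 2000, for $k=2$.

For $n=5$ the literature contains upper bounds. Let $\vartheta=7/64$ be the known exponent towards the Ramanujan conjecture. K\i ral and Young \cite{KY} proved $\mathscr M_5(q)\ll q^{\vartheta+\ve}$ for $k\in\{4,6,8,10,14\}$. Blomer and Khan \cite{BK} proved the analogue for Maass forms, and Yang \cite{Ya} extended it to number fields. Blomer, Humphries, Khan and Milinovich \cite{BHKM} lowered the exponent to $\vartheta/3+\ve$ in the Maass case. Even with $\vartheta=0$, these bounds would not determine the order of magnitude. See \cite{Kh} for a similar bound in the weight aspect.

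We prove an asymptotic formula for $n=5$.

\subsection{Main Results}

Throughout, $k\ge80$ is a fixed even integer and $q$ is a large prime.

\begin{thm}\label{main}
We have
\[
\mathscr M_5(q)=P_{10}(\log q)+O_{k,\ve}\big((\log q)^{9/2+\ve}\big),
\]
where $P_{10}$ is a polynomial of degree $10$ with leading coefficient
\[
\frac1{302400}\prod_p\Big(1-\frac1p\Big)^3\Big(1+\frac3p+\frac1{p^2}\Big).
\]
\end{thm}

This is the central case of a formula with shifts. Let $\epsilon_f=\pm1$ be the root number, and put
\[
X(z)=\Big(\frac{\sqrt q}{2\pi}\Big)^{z}\frac{\Gamma(k/2+z)}{\Gamma(k/2)},\qquad
\Lambda_f(z)=X(z)L(\tfrac12+z,f)=\epsilon_f\Lambda_f(-z).
\]
For a vector $\alpha=(\alpha_j)$ write $X(\alpha)=\prod_jX(\alpha_j)$ and
\[
Z(\alpha)=\prod_p\frac2\pi\int_0^\pi\prod_j\Big(1-\frac{2\cos\phi}{p^{1/2+\alpha_j}}+\frac1{p^{1+2\alpha_j}}\Big)^{-1}\sin^2\phi\,d\phi .
\]
Then $Z(\alpha)=A(\alpha)\prod_{i<j}\zeta(1+\alpha_i+\alpha_j)$, where the Euler product $A(\alpha)$ is holomorphic and bounded for $\Re\alpha_j\ge-1/8$. Call a vector of signs $\epsilon$ \emph{even} if $\prod_j\epsilon_j=1$. The main term predicted in \cite{CFKRS} is
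\[
\mathscr R(\alpha)=\sum_{\epsilon\text{ even}}X(\epsilon\alpha)Z(\epsilon\alpha).
\]
It is holomorphic near $0$, and $P_{10}(\log q)=\mathscr R(0,0,0,0,0)$.

\begin{thm}\label{shift}
Uniformly for complex $\alpha_1,\dots,\alpha_5$ with $|\alpha_j|\le10^{-3}$,
\[
\mathscr M(\alpha):=\sum_{f\in H_k(q)}\omega_f\prod_{j=1}^5\Lambda_f(\alpha_j)=\mathscr R(\alpha)+O_{k,\ve}\big((\log q)^{9/2+\ve}\big).
\]
\end{thm}

Since $L(\frac12,f)\ge0$ \cite{Gu} and $\omega_f^{-1}\asymp qL(1,\mathrm{Sym}^2f)\ll q\log^3q$, we obtain the following bound.

\begin{cor}
For $f\in H_k(q)$ we have $L(\frac12,f)\ll_k q^{1/5}(\log q)^{13/5}$.
\end{cor}

\subsection{Background and Method}

We start as in \cite{KY,BK}. One $L$-value is opened as a sum over $\ell\lesssim\sqrt q$. Spectral reciprocity then turns the fourth moment of level $q$, twisted by $\lambda_f(\ell)$, into a fourth moment of level $\ell$, twisted by $\lambda_f(q)$. Formulae of this type are due to Kuznetsov and Motohashi \cite{Mo2} in level one, and to Blomer--Khan \cite{BK} and Yang \cite{Ya} in general level. We need four independent shifts and exact main terms, so we derive a version in \S\S\ref{sec:an}--\ref{sec:main}, using the additive divisor sums of \cite{DFI2,KMV,Mo1}. As in \cite{BHKM}, we remove $\lambda_f(q)$ by Cauchy--Schwarz over all dual levels together. Two further ingredients are needed.

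The first is an eighth moment bound on average over the level, with only logarithmic losses. It follows from a large sieve inequality for newforms of varying level. We reduce this to an inequality for points of $\mathbb P^1(\mathbb Q)$, which is closely related to Young's large sieve for rationals \cite{Y2}. Its proof uses the divisor switching behind the $\delta$-symbol of \cite{DFI1}, with weights chosen to be positive definite. Switching of levels appears earlier in \cite{DI,BHKM}.

This is still not enough at the central point. There the eighth moment should have size $\log^{28}q$, so Cauchy--Schwarz gives at best $\log^{14}q$, which exceeds the main term. The second ingredient is to move the shifts. If four of them are imaginary and well separated, the error is $O(\log^{9/2+\ve}q)$, and the fifth may vary in a vertical strip of fixed width. By symmetry, any of the five shifts can be the one that varies. Convexity spreads the bound to a complex neighbourhood of the origin, and the maximum principle recovers the centre. This is a quantitative form of the tube domain argument used for multiple Dirichlet series in \cite{DGH}.

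\subsection{Remarks}

Theorem \ref{main} confirms the top six coefficients of $P_{10}$. It does not confirm the other five, and it gives no power saving. The condition $k\ge80$ ensures convergence in the reciprocity formula. We have not optimized it, and smaller weights are not treated here.

Implied constants may depend on $k$ and $\ve$. We write $U\pc V$ if $|U|\le Ce^{C|\alpha|}V$ for such a constant $C$, where $\alpha$ is the vector of shifts under discussion. For four or five shifts, put
\[
P(\alpha)=\prod_{i<j}(\alpha_j^2-\alpha_i^2).
\]

\section{Preliminaries}

\subsection{Newforms}

Let $\nu(d)=d\prod_{p\mid d}(1+1/p)$. Let $\SF_0(d)$ be the set of cuspidal newforms on $\Gamma_0(d)$, either holomorphic of weight $\kappa$ or Maass with parameter $t$. Let $\SF(d)$ also contain the Eisenstein newforms. These have $L(s,f)=L(s+it,\chi)L(s-it,\bar\chi)$, with $t$ real and $\chi$ primitive of conductor $\sqrt d$. Put $T_f=\kappa$ or $T_f=1+|t|$ accordingly. By \cite[Appendix 2]{Ki}, $|\lambda_f(p)|\le2p^{7/64}$ and $|\Im t|\le7/64$.

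For $f\in\SF_0(d)$, scale $f$ (or $y^{\kappa/2}f$) to have $L^2$-norm one on $\Gamma_0(d)\backslash\mathbb H$. Write its $n$-th Fourier coefficient, $n\ge1$, as $\sqrt{\omega_f}\,\lambda_f(n)n^{-1/2}W_f(ny)$, where
\[
W_f(y)=\sqrt{y\cosh\pi t}\,K_{it}(2\pi y)\quad\text{or}\quad W_f(y)=\Big(\frac{(4\pi)^{\kappa-1}}{\Gamma(\kappa-1)}\Big)^{1/2}y^{\kappa/2}e^{-2\pi y}.
\]
This extends the definition of $\omega_f$. Put $w_f=\nu(d)\omega_f$.

Cauchy's identity for Schur polynomials gives
\begin{equation}\label{schur}
\prod_jL(s+\alpha_j,f)=\sum_n\sum_{(m,d)=1}\frac{A_\alpha(n,m)\lambda_f(n)}{(nm^2)^s},
\end{equation}
where $A_\alpha$ is multiplicative and $A_\alpha(p^i,p^j)=s_{(i+j,j)}(p^{-\alpha_1},p^{-\alpha_2},\dots)$.

Let $\tau_b(n)=\sum_{n_1n_2=|n|}(n_1/n_2)^b$. For $(\ell,rd)=1$, the Hecke relations give
\begin{equation}\label{local}
\sum_n\frac{\tau_b(rn)\lambda_f(\ell n)}{n^s}=\frac{L(s+b,f)L(s-b,f)}{\zeta(2s)\prod_{p\mid d}(1-p^{-2s})}\prod_{p\mid r\ell}E_p .
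\end{equation}
For $p^i\,\|\,r$, with $\chi_p=1_{p\nmid d}$ and $\tau_b(p^{-1})=0$,
\[
E_p=\frac{\tau_b(p^i)-\tau_b(p^{i-1})\lambda_f(p)p^{-s}+\chi_p\tau_b(p^{i-2})p^{-2s}}{1-\chi_pp^{-2s}}.
\]
For $p^i\,\|\,\ell$, interchange $\tau_b$ and $\lambda_f$. If $b$ is imaginary and $\Re s\ge\frac12$, then $\prod_{p\mid r}E_p\ll r^\ve$. If moreover $|\lambda_f(p)|\le2$, then $\prod_{p\mid\ell}E_p\ll\ell^\ve$.

\subsection{Petersson and Kuznetsov Formulae}

Let $\varphi(x)=2\pi i^kJ_{k-1}(4\pi x)$. We use the trace formulae as recorded in \cite[\S2]{BHKM}, with the orthonormal bases of oldforms from \cite[\S5]{BM} and, for Eisenstein series, \cite[\S8]{Y1}. See also \cite[\S2]{PY}.

\begin{lem}\label{trace}
For each newform $f$ and each $r\ge1$ there is a form
\[
[m,n]_{f,r}=\sum_{r_1,r_2\mid r}\xi_{f,r}(r_1,r_2)\sqrt{r_1r_2}\,\lambda_f(m/r_1)\lambda_f(n/r_2),
\]
where $\xi_{f,1}=1$ and $\xi_{f,r}\ll r^\ve$ is rational in the $\lambda_f(p)$, $p\mid r$, such that the following hold for $m,n\ge1$. First,
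\[
\Delta_N(m,n):=\delta_{m,n}+\sum_{N\mid c}\frac{S(m,n;c)}c\varphi\Big(\frac{\sqrt{mn}}c\Big)=\frac1{\nu(N)}\sum_{dr=N}\sum_{f\in H_k(d)}w_f[m,n]_{f,r}.
\]
Second, if $x^j\phi^{(j)}(x)\ll\min(x,x^{-3/2})$ for $j\le3$, then
\[
\sum_{N\mid c}\frac{S(m,\pm n;c)}c\phi\Big(\frac{\sqrt{mn}}c\Big)=\frac1{\nu(N)}\sum_{dr=N}\int_{\SF(d)}[m,n]_{f,r}\int_0^\infty\phi(x)\mathcal J_f^\pm(x)\frac{dx}x\,dw(f).
\]
The measure $dw$ gives mass $w_f$ to a cusp form. On the Eisenstein series attached to $\chi$ it is $d^{o(1)}|L(1+2it,\chi^2)|^{-2}dt\ll(dT_f)^\ve dt$. Up to normalizing constants and signs, $\mathcal J_f^\pm(x)$ is one of
\[
\frac{J_{2it}(4\pi x)-J_{-2it}(4\pi x)}{\sinh\pi t},\qquad \cosh(\pi t)K_{2it}(4\pi x),\qquad J_{\kappa-1}(4\pi x),\qquad0.
\]
\end{lem}

These kernels are $O(1+x^{-1/4})$, uniformly in $f$.

\subsection{Vorono\"i Summation and Ramanujan Sums}

For $(x,c)=1$ let $D_b(s,x/c)=\sum_{n\ge1}\tau_b(n)e(nx/c)n^{-s}$. The following is \cite[Lemma 3.7]{Mo1}.

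\begin{lem}\label{vor}
Let $b\ne0$ and $|\Re b|<1/4$. The only poles of $D_b(s,x/c)$ are at $s=1\pm b$, with residues $\zeta(1\pm2b)c^{-1\mp2b}$. Moreover
\[
D_b(s,x/c)=c^{1-2s}\sum_\pm G^\pm(1-s)D_b(1-s,\mp\bar x/c),
\]
where $G^+(w)$ and $G^-(w)$ are $2(2\pi)^{-2w}\Gamma(w+b)\Gamma(w-b)$ times $\cos\pi w$ and $\cos\pi b$ respectively.
\end{lem}

By convexity, $D_b(s,x/c)\ll_b(c(1+|s|))^{3/2-\Re s}$ for $-\frac12\le\Re s\le\frac32$, away from the poles. Since $G^++G^-$ vanishes at $1\pm b$, letting $s\to\mp b$ gives
\begin{equation}\label{special}
D_b(\mp b,x/c)+D_b(\mp b,-x/c)=-\zeta(\mp2b).
\end{equation}

Put $r_c(n)=S(n,0;c)$ and $U_{N,z}(c)=\zeta(1+2z)((c,N)/N)^{1+2z}$. Multiply $\sum_{c\mid m}r_c(n)=m1_{m\mid n}$ by $m^{-1-2z}$ and sum over the multiples $m$ of $N$. For $\Re z>\frac12$ this gives
\begin{equation}\label{ram}
\sum_cU_{N,z}(c)\frac{r_c(n)}{c^{1+2z}}=1_{N\mid n}\,N^{-2z}\sigma_{-2z}(n/N),
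\end{equation}
where $\sigma_{-2z}(h)=|h|^{-z}\tau_z(h)$ for $h\neq0$, and $\sigma_{-2z}(0)=\zeta(2z)$.

\section{A Large Sieve with Varying Level}

\begin{prop}\label{LS}
For $Q,N\ge1$ and complex $a_n$,
\[
\sum_{d\le Q}\sum_{f\in\SF_0(d)}\frac{w_f}{T_f^3}\Big|\sum_{N\le n<2N}a_n\lambda_f(n)\Big|^2\ll(Q^2+N)\log^2(2QN)\sum_n|a_n|^2 .
\]
\end{prop}

The notation in this section is local to it.

\subsection{Points of the Projective Line}

Let $v$ run over the primitive vectors of $\mathbb Z^2$ up to sign, and let $b(v)$ have finite support. Define
\[
\chi_d(c)=\sum_{m\mid(d,c)}\mu(d/m)\nu(m),\qquad K_d(b)=\sum_{v,v'}b(v)\overline{b(v')}\chi_d(\det(v,v')),
\]
so that $\nu(m)1_{m\mid c}=\sum_{d\mid m}\chi_d(c)$. For $m\mid d$ define a function on $\mathbb P^1(\mathbb Z/d)$ by
\[
B_m(x)=\nu(m)\sum_{v=x\text{ in }\mathbb P^1(\mathbb Z/m)}b(v).
\]
For the uniform probability measure, the Chinese remainder theorem gives $\langle B_m,B_{m'}\rangle=\sum_{n\mid(m,m')}K_n(b)$. Hence
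\begin{equation}\label{psd}
K_d(b)=\Big\|\sum_{m\mid d}\mu(d/m)B_m\Big\|^2\ge0 .
\end{equation}

\begin{lem}\label{P1}
Let $g\in\SL_2(\mathbb R)$, $N\ge2$ and $R^2\le N$. If $b$ is supported on $R\le|vg|\le2R$, then $\sum_{d\le\sqrt N}K_d(b)\ll N\log^2N\,\|b\|^2$.
\end{lem}

\begin{proof}
We choose absolute constants in this order: $\delta$ small, $C$ large, $\eta$ small. We may assume that $N$ is large. Cut the annulus into $O(1)$ pieces, and move each piece by a rotation and a diagonal matrix. By \eqref{psd} it suffices to treat the case
\[
vg=(r,ry),\qquad1\le r\le1+\eta,\qquad|y|\le N.
\]
Then $c:=\det(v,v')=\lambda x$, where $\lambda=rr'$ and $x=y'-y$. In particular $|c|\le3N$. Distinct points have $|x|\ge1/2$, so there are $O(N)$ points. Put $Q=C\sqrt{N\log N}$ and $D=N^5$.

\emph{Step 1: switching divisors.} Let $\gamma$ be completely multiplicative with $\gamma(p)=1/(p^2+p)$, and put
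\[
\rho_0(x)=xe^{-x},\qquad\rho(x)=\sum_{j\ge1}\gamma(j)\rho_0(x/j).
\]
We have $j^2\gamma(j)\le1$. Also $j^2\gamma(j)$ has mean $\gg1$ on dyadic intervals, by Jensen's inequality. Thus $\rho(x)\asymp\min(x,1/x)$ and $(x\partial_x)^i\rho(x)\ll\min(x,1/x)$. Consider
\[
\sum_{m\mid c,\ m\le D}\rho\Big(\frac m{\lambda Q}\Big)-\sum_{m\mid c}\rho\Big(\frac{|x|}{mQ}\Big).
\]
For $v\ne v'$ this vanishes, by $m\mapsto|c|/m$. For $v=v'$ it is $O(Q\log N)$. It also equals $\sum_d\chi_d(c)(W_d(\lambda)-g_d(x))$, where
\[
W_d(\lambda)=\sum_{d\mid m,\ m\le D}\frac{\rho(m/(\lambda Q))}{\nu(m)},\qquad g_d(x)=\sum_{d\mid m}\frac{\rho(|x|/(mQ))}{\nu(m)}.
\]
The terms $d>D/2$ are non-negative if $v=v'$. If $v\ne v'$ they total $O(N^3/D)$, since $\chi_d(c)\ll N^2$. Therefore
\begin{equation}\label{id}
\sum_{d\le D/2}\sum_{v,v'}b(v)\overline{b(v')}\chi_d(c)\big(W_d(\lambda)-g_d(x)\big)e^{-|x|/N}\le O(Q\log N)\|b\|^2.
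\end{equation}

\emph{Step 2: the weights.} Let $k_M(\xi)=2M/(1+(2\pi M\xi)^2)$ be the Fourier transform of $e^{-|x|/M}$, and let $\hat\rho_0$ be that of $\rho_0(|x|)$. Fourier inversion and Poisson summation give
\begin{gather*}
\sum_{n\ge1}\frac{\rho_0(|x|/n)}n=\int p(\xi)(1-\cos2\pi\xi x)\,d\xi,\\
p(\xi)=-\sum_{n\ge1}\hat\rho_0(n\xi)=1-\Big(2\xi\sinh\frac1{2\xi}\Big)^{-2}.
\end{gather*}
Thus $p\asymp k_1$ and $\int p=1$. Comparing Euler products, we find
\begin{equation}\label{conv}
\frac{\nu(d)}{\nu(dn)}=\sum_{n_1n_2=n,\ (n_1,d)=1}\frac{\mu(n_1)\gamma(n_1)}{n_2}.
\end{equation}
The function $\gamma$ was chosen to cancel this M\"obius factor. We obtain $g_d(x)=L_d-\int p_d(\xi)e(\xi x)\,d\xi$, where
\[
p_d(\xi)=\frac1{\nu(d)}\sum_{j\mid d^\infty}\gamma(j)\,jdQ\,p(jdQ\xi)\ge0,\qquad L_d=\int p_d\asymp\frac1{\nu(d)}.
\]

Next let $B(h)=\sum_n\rho_0(nh)/n=h/(e^h-1)$, so that $(h\partial_h)^i(B-1)\ll\min(h,1)$. By \eqref{conv}, if the condition $m\le D$ is dropped, then $\nu(d)W_d(\lambda)$ becomes
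\[
\sum_{(n,d)=1}\sum_j\mu(n)\gamma(n)\gamma(j)B\Big(\frac{nd}{j\lambda Q}\Big).
\]
Dropping the condition costs $O(Q/D)$, and replacing $B$ by $1$ gives $\nu(d)L_d$. Hence
\begin{equation}\label{Wd}
\partial_\lambda^i(W_d(\lambda)-L_d)\ll\frac1{\nu(d)}\frac dQ\log\frac{2Q}d\qquad(d\le Q,\ 0\le i\le2).
\end{equation}
Put $\theta_d=\nu(d)^{-1}\min(dQ/N,1,Q/d)$, and note that $\log(2Q)/Q\ll C^{-2}Q/N$. Then
\begin{equation}\label{Wder}
W_d'(\lambda),\ W_d''(\lambda)\ll\theta_d .
\end{equation}
This follows from \eqref{Wd} if $d\le Q$, and from the bounds for $\rho$ if $d>Q$.

\emph{Step 3: positivity.} The Fourier transform of $(W_d(1)-g_d(x))e^{-|x|/N}$ is
\[
\tilde p_d=(W_d(1)-L_d)k_N+p_d*k_N .
\]
We claim that $\tilde p_d\gg\theta_dk_N$ for $d\le D/2$.

If $d\le\delta Q$, the term $j=1$ gives $p_d*k_N\gg\nu(d)^{-1}k_{dQ}*k_N\gg\theta_dk_N$. By \eqref{Wd}, $W_d(1)-L_d\ll(\delta\log(2/\delta)+C^{-2})\theta_d$. The claim follows in this range.

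If $d>\delta Q$, the term $m=d$ gives $W_d(1)\gg\delta\theta_d$. By convexity of $1/x$,
\[
\tfrac12\big(k_N(\xi+\xi')+k_N(\xi-\xi')\big)\ge\frac{k_N(\xi)}{1+(2\pi N\xi')^2}.
\]
Integrating against $p_d(\xi')$ gives $p_d*k_N\ge L_d(1-O(N/(dQ)))k_N$. Since $L_dN/(dQ)\ll\delta^{-1}C^{-2}\theta_d$, the claim follows again.

\emph{Step 4: absorbing the variation in $\lambda$.} Let $\Delta$ be the norm of the non-negative form $\mathcal K=\sum_{d\le D/2}\theta_dK_d$ on our set of points. Take $b$ with $\|b\|=1$ and $\mathcal K(b)=\Delta$, and put $b_\xi(v)=b(v)e(-\xi y)$. For $|\xi|\le1/(100N)$ we have $\|b_\xi-b\|\le1/10$, so $\mathcal K(b_\xi)\ge\Delta/2$. With $W_d(1)$ in place of $W_d(\lambda)$, the left side of \eqref{id} is therefore
\[
\int\sum_d\tilde p_d(\xi)K_d(b_\xi)\,d\xi\gg\int k_N(\xi)\mathcal K(b_\xi)\,d\xi\gg\Delta .
\]
By \eqref{Wder}, a smooth cutoff at scale $\eta$ and Mellin inversion,
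\[
W_d(\lambda)-W_d(1)=\int m_d(t)\lambda^{it}dt,\qquad m_d(t)\ll\frac{\theta_d\eta^2}{(1+\eta|t|)^2},
\]
for $1\le\lambda\le(1+\eta)^2$. As $\lambda^{it}=r^{it}r'^{it}$, Cauchy--Schwarz shows that this difference contributes $O(\eta\Delta)$ to \eqref{id}. For small $\eta$ we conclude that $\Delta\ll Q\log N$. Finally, $\theta_d\gg N^{-1/2}/\log\log N$ for $d\le\sqrt N$, which proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{LS}}

Fix the weight $\kappa$, with $\kappa=0$ for Maass forms, and use the unitary slash operator. Let $Y$ be bounded and supported on $[y_0,2y_0]$, with $y_0\ge1/(4\pi)$. Norms and inner products involving $Y$ are taken with respect to $dy/y^2$. Put
\[
\phi(z)=\sum_{N\le n<2N}\frac{\bar a_n}{\sqrt n}Y(ny)e(nx),\qquad F_d=\sum_{m\mid d}\mu(d/m)\nu(m)\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(m)}\phi|\gamma .
\]
Let $b_z(v)=(\phi|\gamma)(z)$, where $\gamma\in\SL_2(\mathbb Z)$ has bottom row $v$. We have $1/\Im\gamma z=|vg|^2$ for some $g\in\SL_2(\mathbb R)$ depending only on $z$. So $b_z$ is supported on an annulus as in Lemma \ref{P1}, with $R^2\ll N$. Identifying $\Gamma_0(d)\backslash\SL_2(\mathbb Z)$ with $\mathbb P^1(\mathbb Z/d)$, we get from \eqref{psd}
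\[
\frac1{\nu(d)}\int_{\Gamma_0(d)\backslash\mathbb H}|F_d|^2\frac{dx\,dy}{y^2}=\int_{\SL_2(\mathbb Z)\backslash\mathbb H}K_d(b_z)\frac{dx\,dy}{y^2}.
\]
The same integral of $\|b_z\|^2$ unfolds to $\|a\|^2\|Y\|^2$.

A newform of level $d$ is orthogonal to the terms $m<d$ of $F_d$. Unfolding the term $m=d$, and applying Bessel's inequality and Lemma \ref{P1}, we obtain
\[
\sum_{d\le Q}\sum_fw_f|\langle W_f,Y\rangle|^2\Big|\sum_na_n\lambda_f(n)\Big|^2\ll(Q^2+N)\log^2(2QN)\|a\|^2\|Y\|^2,
\]
where $f$ runs over the newforms of level $d$ and weight $\kappa$.

For $\kappa\ge2$ let $Y$ be the restriction of $W_f$ to $[y_0,2y_0]$, with $y_0=(\kappa-1)/(4\pi)$. Then $\|Y\|\asymp1$, and we sum over $\kappa$ with weight $\kappa^{-3}$.

For $\kappa=0$ take $Y_\tau=y^{1/2+i\tau}1_{[1,2]}$ and integrate against $d\tau/(1+\tau^2)$. For large $t$ and $y\in[1,2]$,
\[
K_{it}(2\pi y)=\Re\big(\Gamma(it)(\pi y)^{-it}\big)+O(|\Gamma(it)|/t),
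\]
so $|\langle W_f,Y_\tau\rangle|^2\gg1/t$ for $|\tau-t|\le1$. Hence $\int|\langle W_f,Y_\tau\rangle|^2d\tau/(1+\tau^2)\gg T_f^{-3}$. For bounded $t$, real or imaginary, the same bound holds by compactness. \qed

\section{Bounds for the Dual Moment}

In this section $\beta\in(i\mathbb R)^4$, $1\le Q<q$, and $\mathcal L_f(\beta)=\prod_{j=1}^4L(\frac12+\beta_j,f)$.

\begin{lem}\label{eighth}
We have
\[
\sum_{d\le Q}\sum_{f\in\SF_0(d)}w_fT_f^{-11}|P(\beta)\mathcal L_f(\beta)|^2\pc Q^2(\log q)^{7+\ve}.
\]
\end{lem}

\begin{proof}
Let $\|\cdot\|$ be the weighted $\ell^2$-norm in the statement. As in \cite{HY}, we insert a polynomial to cancel poles, namely
\[
\Pi(z)=\prod_{i<j}(\beta_j-\beta_i)(\beta_i+\beta_j+2z).
\]
It is invariant under $(\beta,z)\mapsto(-\beta,-z)$. The functional equation therefore gives $|P(\beta)\mathcal L_f(\beta)|\le|I(\beta)|+|I(-\beta)|$, where
\[
I(\beta)=\frac1{2\pi i}\int_{(1)}\Pi(z)\,d^{2z}\prod_j\frac{L_\infty(\frac12+\beta_j+z,f)}{L_\infty(\frac12+\beta_j,f)}L(\tfrac12+\beta_j+z,f)\,e^{z^2}\frac{dz}z .
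\]
For $0<\Re z\le1$, the product of the gamma quotients is $\pc T_f^4e^{O(|z|)}$.

Insert \eqref{schur} and remove the condition $(m,d)=1$ by M\"obius inversion. Then $I=\sum_{h\mid d}\mu(h)I_h$, where in $I_h$ the product of $L$-functions is replaced by
\[
\sum_n\frac{C_h(n,z)\lambda_f(n)}{n^{1/2+z}},\qquad C_h(n,z)=\sum_{h\mid m}\frac{A_\beta(n,m)}{m^{1+2z}}.
\]
For squarefree $h$ and $\Re z,\delta>0$, the series $\sum_n|C_h(n,z)|^2n^{-1-\delta}$ is an Euler product. Its factors at $p\mid h$ are $O(p^{-2})$. The others are
\[
1+2\Re\sum_{i<j}p^{-1-2z-\beta_i-\beta_j}+\Big|\sum_jp^{-\beta_j}\Big|^2p^{-1-\delta}+O(p^{-2}).
\]
The series is thus
\[
\ll\frac{\tau_0(h)^{O(1)}}{h^2}\zeta(1+\delta)^4\prod_{i<j}|\zeta(1+2z+\beta_i+\beta_j)\zeta(1+\delta+\beta_i-\beta_j)|^2 .
\]
The factor $|\Pi(z)|^2$ compensates for every pole in the last product. Taking $\delta=1/\log3N$, we find for $0<\Re z\le1$ that
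\begin{equation}\label{norm}
|\Pi(z)|^2\sum_{n\le2N}\frac{|C_h(n,z)|^2}n\pc e^{O(|z|)}\frac{\tau_0(h)^{O(1)}}{h^2}\log^43N .
\end{equation}

Split $I_h$ into dyadic blocks $N\le n<2N$, and apply Minkowski's inequality and Proposition \ref{LS}. For $N\le Q^2$, first move to $\Re z=1/\log q$. There are $O(\log q)$ such blocks, so by Cauchy--Schwarz and \eqref{norm} their total norm is
\[
\pc\tau_0(h)^{O(1)}h^{-1}Q(\log q)^{1+1/2+2}\log\log q .
\]
For $N>Q^2$, stay on $\Re z=1$. Such a block has norm $\pc\tau_0(h)^{O(1)}h^{-1}Q^2N^{-1/2}\log^33N$. Hence $\|I_h\|\pc\tau_0(h)^{O(1)}h^{-1}Q(\log q)^{7/2+\ve}$.

Finally, with $\eta=1/\log\log q$,
\[
|I|^2\le\prod_{p\mid d}(1+p^{\eta-1})\sum_{h\ge1}\mu(h)^2h^{1-\eta}|I_h|^2 .
\]
Both the product and $\sum_h\tau_0(h)^{O(1)}h^{-1-\eta}$ are at most $(\log\log q)^{O(1)}$.
\end{proof}

Define
\[
R(d)=\int_{\SF(d)}T_f^{-10}(1+|\lambda_f(q)|)\,|P(\beta)\mathcal L_f(\beta)|\,dw(f).
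\]

\begin{cor}\label{Rd}
We have $\sum_{d\le Q}R(d)\pc Q^{3/2}(Q+\sqrt q)^{1/2}(\log q)^{9/2+\ve}$.
\end{cor}

\begin{proof}
Burgess's bound $L(s,\chi)\ll|s|r^{3/16+\ve}$, for $\Re s=\frac12$ and $\chi$ of conductor $r$ \cite[Theorem 12.9]{IK}, shows that the Eisenstein series contribute $\pc\sum_{r\le\sqrt Q}r^{5/2+\ve}\ll Q^2$.

For Maass cusp forms use the Kuznetsov formula \cite[Theorem 16.3]{IK} with the positive test function $(4+t^2)^{-2}$. Its Bessel transform is $O(\min(1,x^{3/4}))$, as one sees by moving the contour to $\Re(2it)=3/4$ for small $x$. For $n\in\{1,q\}$ and $d<q$, positivity and Weil's bound give
\[
\sum_f\omega_fT_f^{-4}\lambda_f(n)^2\ll1+\sum_{d\mid c}\frac{|S(n,n;c)|}c\min\Big(1,\frac nc\Big)^{3/4}\ll1+\frac{\tau_0(d)\sqrt q\log q}d .
\]
For holomorphic forms the left side is $O(1)$, by Deligne's bound and Petersson's formula. Thus
\[
\sum_{d\le Q}\sum_{f\in\SF_0(d)}w_fT_f^{-4}(1+\lambda_f(q)^2)\ll Q(Q+\sqrt q)(\log q)^{2+\ve}.
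\]
Now apply Cauchy--Schwarz and Lemma \ref{eighth}.
\end{proof}

\section{Analysis for the Integral Transforms}\label{sec:an}

From here through \S\ref{sec:sum} we write
\[
\alpha=(u+a,\,u-a,\,v+b,\,v-b),\qquad\beta=(u+v,\,u-v,\,a+b,\,a-b).
\]
The twelve forms $\beta_i\pm\beta_j$ agree up to sign and order with the $\alpha_i\pm\alpha_j$, so $P(\beta)=\pm P(\alpha)$. The eight numbers $\pm\beta_j$ are the numbers $\frac12\sum_j\epsilon_j\alpha_j$ with $\epsilon$ even.

Let $\mathcal D$ be the convex tube in which $\Re(u,v,a,b)$ is within $10^{-3}$, in each coordinate, of a point $(6t,2t,2t,0)$ with $0\le t\le1$. We call the part with $t=1$ the \emph{initial region}. We assume $b\ne0$. Define
\[
\Phi(w)=i^k(2\pi)^{2v+2w}\frac{\Gamma(k/2-v-w)}{\Gamma(k/2+v+w)},\qquad\Psi(\pm y)=\frac1{2\pi i}\int_{(3/2)}\Phi(w)G^\pm(w)y^{-w}dw
\]
for $y>0$. The integral converges absolutely in the initial region.

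\begin{lem}\label{Psi}
For $y\ne0,1$, $\Psi(y)$ continues holomorphically to $\alpha\in\mathcal D$. For fixed $j$,
\[
\Psi^{(j)}(y)\pc\begin{cases}|y|^{\Re v-k/2-j},&|y|\ge2,\\|1-y|^{-j-1/200},&1/20\le|y|\le2.\end{cases}
\]
For $|y|\le1/5$, of either sign, $\Psi(y)=\sum_\pm|y|^{\pm b}\Psi_\pm(y)$. Here $\Psi_\pm$ is holomorphic and $\pc|b|^{-1}$ on the disc $|y|\le1/5$, and
\begin{equation}\label{lead}
\Psi_\pm(0)=\Phi(\mp b)\,\zeta(1\pm2b)/\zeta(\mp2b).
\end{equation}
\end{lem}

\begin{proof}
For $|\arg z|<\pi$ let
\[
\Omega(z)=\frac1{2\pi i}\int_{(3/2)}\frac{\Gamma(k/2-v-w)\Gamma(w+b)\Gamma(w-b)}{\Gamma(k/2+v+w)}z^{-w}dw .
\]
Up to the factor $i^k(2\pi)^{2v}$, the values $\Psi(-y)$ and $\Psi(y)$ are $2\cos(\pi b)\Omega(y)$ and $\Omega(-y+i0)+\Omega(-y-i0)$. Put $B_\pm=k/2-v\pm b$. The integrals of Barnes and Euler for ${}_2F_1(B_+,B_-;k;-1/z)$ give
\[
\Omega(z)=\frac{\Gamma(B_+)}{\Gamma(k-B_-)}z^b\int_0^1t^{B_--1}(1-t)^{k-B_--1}(z+t)^{-B_+}dt .
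\]
For $\pm\Im z\ge0$, replace the path by the two segments through $(1\pm i)/2$. On them $|z+t|\gg\min(|z|+|t|,|z+1|+|1-t|)$. This gives the continuation. Differentiating under the integral gives the bounds, since $k-B_+-B_-=2v$.

For small $z$, move the Barnes integral to the left. The poles $w=\mp b-j$ give $z^{\pm b}$ times a hypergeometric series. Its coefficients are $\pc|b|^{-1}4^j(j+1)$, because $|(x)_j|\le2^{|x|+j}j!$. Since $(ye^{\pi i})^{\pm b}+(ye^{-\pi i})^{\pm b}=2\cos(\pi b)y^{\pm b}$, the same series serves for both signs of $y$. The first residue is $2(2\pi)^{\pm2b}\Gamma(\mp2b)\cos(\pi b)\Phi(\mp b)$, which is \eqref{lead}.
\end{proof}

Let $\varrho=a+v-u$. For signs $\eta$ and $\sigma$ define
\begin{gather*}
F_\eta(y)=1_{y+\eta>0}\,(y+\eta)^{\varrho-1}\Psi\Big(\frac y{y+\eta}\Big),\qquad\tilde F_\eta^\pm(w)=\int_0^\infty F_\eta(\pm y)y^{w-1}dy,\\
\Xi^\sigma(w)=\sum_{\eta}\sum_\pm\tilde F^\pm_\eta(w)G^{\mp\sigma\eta}(1-w),\qquad\phi^\sigma(x)=\frac1{2\pi i}\int_{(-1/2)}\Xi^\sigma(w)x^{2w+2a-1}dw,\\
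H(f)=\sum_\sigma\int_0^\infty\phi^\sigma(x)\mathcal J_f^\sigma(x)\frac{dx}x .
\end{gather*}

\begin{lem}\label{H}
These functions are holomorphic for $\alpha\in\mathcal D$, $b\neq0$, with $\tilde F_\eta^\pm$ continued meromorphically in $w$. For $j\le10$,
\[
(x\partial_x)^j\phi^\sigma(x)\pc|b|^{-1}\min(x^{0.96+2\Re a},x^{-12}),\qquad H(f)\pc|b|^{-1}T_f^{-10}.
\]
For Eisenstein series, $H(f)$ is holomorphic in $t$ near the real axis.
\end{lem}

\begin{proof}
By Lemma \ref{Psi}, $F_\eta$ vanishes at $y=-\eta$ to order $k/2+\Re(a-u)-1>30$, with the corresponding bounds for derivatives. At infinity, $y^jF_\eta^{(j)}(y)\pc y^{\Re\varrho-1+1/200}$, and $\Re\varrho\le0.003$. Near $0$, $F_-$ vanishes, and $F_+(y)=\sum_\pm|y|^{\pm b}f_\pm(y)$ with $f_\pm$ holomorphic.

Use a partition of unity and integrate by parts $30$ times. It follows that $\tilde F_\eta^\pm(w)$ is meromorphic for $-9\le\Re w\le0.98$, and for $-9\le\Re w\le2$ in the initial region. Its poles are simple, occur only for $\eta=+$, and lie at $w=-j-b$ and $w=-j+b$ with $j\ge0$. Away from them it is $\pc|b|^{-1}(1+|w|)^{-30}$.

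At such a pole, the residues of $\tilde F_+^+$ and $\tilde F_+^-$ have ratio $(-1)^j$, while $G^+(1-w)=-(-1)^jG^-(1-w)$. So the poles cancel in $\Xi^\sigma$. We have $G^\pm(1-w)\pc(1+|w|)^{1-2\Re w}$. Using the maximum principle near the cancelled poles, we get $\Xi^\sigma(w)\pc|b|^{-1}(1+|w|)^{-13}$ for $-8\le\Re w\le0.98$. Moving the contour to either edge bounds $\phi^\sigma$.

Each kernel $\mathcal J_f^\sigma$ is an eigenfunction of $(x\partial_x)^2\pm(4\pi x)^2$, with eigenvalue $-4t^2$ or $(\kappa-1)^2$. For large $T_f$, we move this operator onto $\phi^\sigma$ five times. This bounds $H(f)$, and the holomorphy follows from the same estimates.
\end{proof}

\section{Setup}

Define the twisted fourth moment
\[
M(\ell;\alpha)=\sum_{f\in H_k(q)}\omega_f\lambda_f(\ell)\prod_{j=1}^4\Lambda_f(\alpha_j).
\]
It is invariant under even sign changes of $\alpha$. For $\ell<q$ and $\alpha$ in the initial region, put
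\begin{multline}\label{Pdef}
\mathscr P(\ell)=\sum_{m,n\ge1}\frac{\tau_a(m)\tau_b(n)}{m^{1/2+u}n^{1/2+v}}\Big\{\zeta(1+2v)\delta_{\ell m,n}\\
+\sum_cU_{q,v}(c)\frac{S(\ell m,n;c)}c\varphi\Big(\frac{\sqrt{\ell mn}}c\Big)\Big\}
\end{multline}
and
\[
\mathscr N(\ell)=q^{u+v}(1-q^{-1-2u})\zeta(1+2u)\mathscr P(\ell).
\]
The braces equal $\zeta(1+2v)\big((1-q^{-1-2v})\Delta_q+q^{-1-2v}\Delta_1\big)(\ell m,n)$. By Lemma \ref{trace} and \eqref{local}, $\mathscr N(\ell)$ continues holomorphically to $\mathcal D$. For imaginary $\alpha$, the forms of level one, in both $\Delta_1$ and $\Delta_q$, contribute $\pc q^{-1+\ve}$.

Let $\psi(g,\ell')=\tau_a(g)g^{-1/2-u}\prod_{p\mid\ell'}(1-p^{-1-2u})$. The Hecke relations for $\lambda_f$ and $\tau_a$ give
\begin{equation}\label{hecke}
\lambda_f(\ell)\sum_m\frac{\tau_a(m)\lambda_f(m)}{m^{1/2+u}}=\sum_{g\ell'=\ell}\psi(g,\ell')\sum_m\frac{\tau_a(m)\lambda_f(\ell'm)}{m^{1/2+u}}.
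\end{equation}
Consequently, for imaginary $\alpha$,
\begin{equation}\label{MN}
M(\ell;\alpha)-X_0(\alpha)\sum_{g\ell'=\ell}\psi(g,\ell')\mathscr N(\ell')\pc q^{-1+\ve}.
\end{equation}
Here $X_0(\alpha)=q^{-u-v}X(\alpha)$ is independent of $q$, and $|X_0(\alpha)|\le1$.

All the main terms of $\mathscr N(\ell)$ will have the same shape. Put
\[
Y(\theta)=q^\theta+q^{-1-\theta}-\tau_v(q)q^{-1-u}.
\]
A \emph{term of type $\theta$} is $c_\theta(\ell;\alpha)Y(\theta)$, with $c_\theta$ independent of $q$. Note that $Y(\theta)=q^\theta(1-q^{-1-2u})$ for $\theta=\beta_1,\beta_2$. Thus the diagonal in \eqref{Pdef} gives a term of type $\beta_1$, with
\[
c_{\beta_1}(\ell;\alpha)=\frac{\zeta(1+2u)\zeta(1+2v)}{\ell^{1/2+v}}\sum_m\frac{\tau_a(m)\tau_b(\ell m)}{m^{1+u+v}}.
\]

Let $Z_\ell(\alpha)=\sum_{g\ell'=\ell}\psi(g,\ell')c_{\beta_1}(\ell';\alpha)$. By \eqref{local}, $P(\alpha)Z_\ell(\alpha)$ is holomorphic and $\pc\ell^{O(1)}$ on $\mathcal D$, and it is $\pc\ell^\ve$ for imaginary $\alpha$. The $\lambda(n)$ are orthonormal for the product of the Sato--Tate measures. So by \eqref{hecke}, in the initial region $Z_\ell(\alpha)$ is the Sato--Tate mean of $\lambda(\ell)\prod_jL(\frac12+\alpha_j)$. For large $\Re z$ it follows, by continuation to $\mathcal D$, that
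\begin{equation}\label{Zsum}
\sum_\ell Z_\ell(\alpha)\ell^{-1/2-z}=Z(\alpha,z).
\end{equation}

\section{Applying the Vorono\"i Summation Formula}

We work in the initial region. In \eqref{Pdef} insert
\[
\varphi(x)=\frac1{2\pi i}\int_{(-1/2)}\Phi(w)x^{2w+2v-1}dw
\]
and open the Kloosterman sum. The off-diagonal part becomes
\[
\sum_{m,c}\frac{\tau_a(m)U_{q,v}(c)}{m^{1/2+u}}\sum_{\substack{x\bmod c\\(x,c)=1}}e\Big(\frac{\ell m\bar x}c\Big)\frac1{2\pi i}\int_{(-1/2)}\Phi(w)\frac{(\ell m)^{w+v-1/2}}{c^{2w+2v}}D_b\Big(1-w,\frac xc\Big)dw .
\]
Move the contour to $\Re w=3/2$. Everything converges absolutely, by $\Phi(w)\ll(1+|w|)^{-2\Re(w+v)}$ and the convexity bound for $D_b$. By \eqref{ram}, the poles $w=\mp b$ contribute
\[
\mathscr E=q^{-2v}\sum_\pm\zeta(1\pm2b)\Phi(\mp b)\sum_{\ell m=qh}\frac{\tau_a(m)\sigma_{-2v}(h)}{m^{1/2+u}}(\ell m)^{v-1/2\mp b}.
\]
On the new line apply Lemma \ref{vor}. The $x$-sum becomes $r_c(\ell m-n)$ with $n\neq0$, and the power of $c$ becomes $c^{-1-2v}$. By \eqref{ram} we obtain
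\begin{equation}\label{triple}
q^{-2v}\sum_{\substack{m\ge1,\ n\ne0,\ h\in\mathbb Z\\\ell m=n+qh}}\frac{\tau_a(m)\tau_b(n)\sigma_{-2v}(h)}{m^{1/2+u}}(\ell m)^{v-1/2}\Psi\Big(\frac n{\ell m}\Big).
\end{equation}
The part $h=0$ contributes a term of type $\beta_2$ to $\mathscr N(\ell)$. Let $\mathscr T$ be the part $h\ne0$.

\section{Applying the Second Vorono\"i and the Kuznetsov Formula}

In \eqref{triple} we now exchange the roles of $(q,h)$ and $(\ell,m)$. Expanding $\tau_a(m)$ by \eqref{ram}, with $N=\ell$ and $z=a$, we get
\[
\mathscr T=\frac{\ell^{1/2+u+a}}{q^{2v}}\sum_{\eta=\pm}\sum_{h,c\ge1}\sigma_{-2v}(h)(qh)^{\varrho-1}\frac{U_{\ell,a}(c)}{c^{1+2a}}\sum_{n\ne0}\tau_b(n)r_c(n+\eta qh)F_\eta\Big(\frac n{qh}\Big).
\]
The $n$-sum equals
\[
\sum_{\substack{x\bmod c\\(x,c)=1}}e\Big(\frac{\eta qhx}c\Big)\sum_\pm\frac1{2\pi i}\int_{(3/2)}\tilde F_\eta^\pm(w)(qh)^wD_b\Big(w,\pm\frac xc\Big)dw .
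\]
We move the contour to $\Re w=-1/2$ and treat the three resulting contributions.

The poles $w=\mp b$ occur for $\eta=+$. By \eqref{special} and \eqref{lead}, their residues are $-r_c(qh)(qh)^{\mp b}\zeta(1\pm2b)\Phi(\mp b)$. Summing over $c$ by \eqref{ram} gives exactly $-\mathscr E$. So these terms cancel $\mathscr E$.

The pole $w=1\pm b$ gives a factor independent of $q$ times
\[
q^{-2v}\sum_{h,c}\sigma_{-2v}(h)(qh)^{\varrho\pm b}(c,\ell)^{1+2a}\frac{r_c(qh)}{c^{2+2(a\pm b)}}.
\]
This is an Euler product. At the prime $q$, apply \eqref{ram} and then \eqref{local}, with $\tau_{1/2+a\pm b}$ in place of $\lambda_f$. The expression equals the same one with $q$ replaced by $1$, multiplied by
\[
q^{-u-v-1/2}\,\frac{\tau_{1/2+a\pm b}(q)-\tau_v(q)q^{-1/2-u}}{1-q^{-1-2u}} .
\]
So these poles contribute terms of types $\beta_3$ and $\beta_4$ to $\mathscr N(\ell)$.

On the line $\Re w=-1/2$ apply Lemma \ref{vor}. Write $(c,\ell)^{1+2a}=\sum_{N\mid(c,\ell)}J(N)$, where $J(N)=N^{1+2a}\prod_{p\mid N}(1-p^{-1-2a})$. The result is the absolutely convergent sum
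\[
\frac{\zeta(1+2a)\ell^{u-a-1/2}}{q^{u+v+1/2}}\sum_{N\mid\ell}J(N)\sum_{h,n\ge1}\frac{\tau_v(h)\tau_b(n)}{h^{1/2+u}n^{1/2+a}}\sum_\sigma\sum_{N\mid c}\frac{S(qh,\sigma n;c)}c\phi^\sigma\Big(\frac{\sqrt{qhn}}c\Big).
\]
By Lemma \ref{H} we may apply Lemma \ref{trace}. We then sum over $h$ and $n$ by \eqref{local}. The contribution to $\mathscr N(\ell)$ is
\begin{equation}\label{dual}
\mathscr S(\ell)=\frac1{\sqrt{q\ell}}\sum_{d\mid\ell}\int_{\SF(d)}\Big(\lambda_f(q)-\frac{\tau_v(q)}{q^{1/2+u}}\Big)\Theta_f(\ell)H(f)\mathcal L_f(\beta)\,dw(f).
\end{equation}
The factors $\zeta(1+2u)$ and $\zeta(1+2a)$ have cancelled against the denominators in \eqref{local}. The finite sum $\Theta_f(\ell)$ collects $\ell^{u-a}$, $J(N)/\nu(N)$, the $\xi_{f,N/d}$, and the Euler factors at $p\mid\ell$. It is independent of $q$, holomorphic on $\mathcal D$, and bounded there for fixed $\ell$. For imaginary $\alpha$ we have $|J(N)|\le\nu(N)$, and so
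\begin{equation}\label{Theta}
\Theta_f(\ell)\ll(\ell/d)^\ve\prod_{p\mid d}(1-1/p)^{-2}\ll(\ell/d)^\ve(\log\log q)^2 .
\end{equation}

\section{Treating the Main Term}\label{sec:main}

The gaps between logarithms of consecutive primes tend to $0$. Hence a trigonometric polynomial in $\log q$ that tends to $0$ along the primes vanishes identically. Looking at the exponents of largest real part, we see also that the functions $q^\lambda$, $\lambda\in\mathbb C$, are linearly independent on the primes $q>\ell$.

\begin{lem}\label{recip}
For $\alpha\in\mathcal D$ with all $\Re\beta_j<\frac12$, and all primes $q>\ell$,
\[
\mathscr N(\ell)=\sum_{\theta\in\{\pm\beta_1,\dots,\pm\beta_4\}}c_\theta(\ell;\alpha)Y(\theta)+\mathscr S(\ell),
\]
with meromorphic coefficients $c_\theta$ independent of $q$.
\end{lem}

\begin{proof}
In the initial region we have proved such an identity, with the four types $\beta_j$ only. The walls $\Re\beta_j=\frac12$ cut $\mathcal D$ into convex chambers. By Lemma \ref{H} and the convexity bound, \eqref{dual} defines a meromorphic function in each chamber.

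Only the Eisenstein series with trivial $\chi$ are affected by a wall. Near a generic point of the wall $\Re\beta_j=\frac12$, their integral continues across it after a small deformation of the $t$-contour. Restoring the contour adds the residues at $\pm it=\frac12-\beta_j$. There $\lambda_f(q)=q^{1/2-\beta_j}+q^{\beta_j-1/2}$, so these residues form a term of type $-\beta_j$.

For generic $\alpha$ the eight functions $q\mapsto Y(\theta)$ are linearly independent. Cramer's rule, applied with finitely many primes, therefore continues the coefficients $c_\theta$ to any domain to which $\mathscr N(\ell)-\mathscr S(\ell)$ continues. Crossing the four walls in turn proves the lemma.
\end{proof}

Symmetry now determines all the coefficients.

\begin{prop}\label{fourth}
For imaginary $\alpha$ and $\ell<q$,
\[
P(\alpha)^2\Big(M(\ell;\alpha)-\sum_{\epsilon\text{ even}}X(\epsilon\alpha)Z_\ell(\epsilon\alpha)\Big)\pc q^{-1+\ve}+\frac{(\log q)^\ve}{\sqrt{q\ell}}\sum_{d\mid\ell}\Big(\frac\ell d\Big)^\ve R(d).
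\]
\end{prop}

\begin{proof}
By continuity we may take $\alpha$ generic. Put
\[
C_\theta=X_0(\alpha)\sum_{g\ell'=\ell}\psi(g,\ell')c_\theta(\ell';\alpha).
\]
First fix $\ell$ and $\alpha$, and let $q\to\infty$. Then $\mathscr S(\ell')\ll q^{-1/2+7/64}$ and $Y(\theta)=q^\theta+O(1/q)$. So \eqref{MN} and Lemma \ref{recip} give
\[
M(\ell;\alpha)=\sum_\theta C_\theta q^\theta+o(1).
\]
Such an expansion is unique, and $C_{\beta_1}=X_0(\alpha)Z_\ell(\alpha)$. Since $M(\ell;\epsilon\alpha)=M(\ell;\alpha)$ for even $\epsilon$, we conclude that $C_\theta=X_0(\epsilon\alpha)Z_\ell(\epsilon\alpha)$ for $\theta=\frac12\sum_j\epsilon_j\alpha_j$.

The $C_\theta$ do not depend on $q$, so we may use these values for every $q>\ell$. As $P(\alpha)C_\theta\pc\ell^\ve$, replacing $Y(\theta)$ by $q^\theta$ costs $\pc q^{-1+\ve}$. The terms $\mathscr S(\ell')$ are bounded by \eqref{Theta}, Lemma \ref{H} and $\psi(g,\ell')\ll g^{-1/2+\ve}\log\log q$. Here one factor $P(\alpha)$ absorbs $1/b$, and the other is $\pm P(\beta)$.
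\end{proof}

\section{Summing over the Twist}\label{sec:sum}

Let $E=\mathscr M-\mathscr R$. It is a symmetric function of five shifts.

\begin{prop}\label{strip}
If $\alpha\in(i\mathbb R)^4$ and $|\Re\alpha_5|\le1/20$, then
\[
P(\alpha,\alpha_5)^2e^{\alpha_5^2}E(\alpha,\alpha_5)\pc(\log q)^{9/2+\ve}.
\]
\end{prop}

\begin{proof}
We may take the shifts generic. The residue theorem and the functional equation give
\[
e^{\alpha_5^2}\Lambda_f(\alpha_5)=\frac1{2\pi i}\int_{(1)}\Lambda_f(z)e^{z^2}\Big(\frac1{z-\alpha_5}+\frac{\epsilon_f}{z+\alpha_5}\Big)dz .
\]
We absorb $\epsilon_f$ by changing the sign of $\alpha_1$. Thus
\[
e^{\alpha_5^2}\mathscr M(\alpha,\alpha_5)=\sum_\pm\sum_\ell\frac{V_\pm(\ell)}{\sqrt\ell}M(\ell;\pm\alpha_1,\alpha_2,\alpha_3,\alpha_4),
\]
where, for any fixed $\sigma\ge1/10$,
\[
V_\pm(\ell)=\frac1{2\pi i}\int_{(\sigma)}\frac{X(z)\ell^{-z}e^{z^2}}{z\mp\alpha_5}\,dz\ll_\sigma\Big(\frac{\sqrt q}\ell\Big)^\sigma .
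\]
Multiply by $P(\alpha,\alpha_5)^2$ and insert Proposition \ref{fourth}. The terms $\ell\ge q$ are negligible, both in the moment and in the main term.

The errors $q^{-1+\ve}$ contribute $\pc q^{-3/4+\ve}$. The other errors contribute
\[
\pc\frac{(\log q)^\ve}{\sqrt q}\sum_{d<q}\frac{R(d)}d\min\Big(\Big(\frac{\sqrt q}d\Big)^{1/10},\Big(\frac{\sqrt q}d\Big)^2\Big).
\]
By Corollary \ref{Rd}, the dyadic range $d\asymp x\sqrt q$ gives
\[
\pc x^{1/2}(1+x)^{1/2}\min(x^{-1/10},x^{-2})(\log q)^{9/2+\ve}.
\]
The sum over dyadic $x$ converges.

By \eqref{Zsum}, the main terms add up to
\[
\sum_{(\epsilon,\epsilon_5)\text{ even}}\frac1{2\pi i}\int_{(1)}X(\epsilon\alpha,z)Z(\epsilon\alpha,z)\frac{e^{z^2}dz}{z-\epsilon_5\alpha_5}.
\]
Move the contour to $\Re z=-1/10$. The poles $z=\epsilon_5\alpha_5$ give $e^{\alpha_5^2}\mathscr R(\alpha,\alpha_5)$. The other poles are $z=-\epsilon_j\alpha_j$ with $j\le4$. They are imaginary, so $|X|\le1$ there. As functions of the shifts, their residues have at most simple poles, along zeros of $P(\alpha,\alpha_5)$. After multiplication by this polynomial, these residues and the remaining integral are $\pc1$.
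\end{proof}

\section{Conclusion}

From now on $\alpha\in\mathbb C^5$. The function $P\mathscr R$ is holomorphic for $|\Re\alpha_j|<1/8$. It changes sign under each reflection $\alpha_i\leftrightarrow\pm\alpha_j$, so it is divisible by $P$. Thus $\mathscr R$ and $E$ are holomorphic in this tube.

\begin{proof}[Proof of Theorem \ref{shift}]
Put
\[
F(\alpha)=P(\alpha)^2E(\alpha)\exp(\alpha_1^2+\dots+\alpha_5^2).
\]
For each $q$, this is holomorphic and bounded for $|\Re\alpha_j|\le1/20$. By the three lines theorem, $x\mapsto\log\sup_{y\in\mathbb R^5}|F(x+iy)|$ is convex.

By Proposition \ref{strip} and symmetry, $F(x+iy)\ll(\log q)^{9/2+\ve}$ uniformly in $y$, whenever $x$ is $\pm\frac1{20}$ times a coordinate vector. Here the Gaussian absorbs the factor $e^{C|\alpha|}$. By convexity the same bound holds for $\sum_j|\Re\alpha_j|\le1/20$. In particular,
\[
P(\alpha)^2E(\alpha)\ll(\log q)^{9/2+\ve}\qquad(|\alpha_j|\le10^{-2}).
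\]

Now let $|\alpha_j|\le10^{-3}$, and restrict to the line $\alpha+z(1,2,3,4,5)$. There $P$ is a polynomial in $z$ of degree $20$, with a fixed non-zero leading coefficient. So $|P|\gg1$ on some circle $|z|=r$ with $\frac1{2000}\le r\le\frac1{1000}$. The maximum principle on this circle gives $E(\alpha)\ll(\log q)^{9/2+\ve}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It remains to evaluate $\mathscr R(0)$. Let $L=\frac12\log q$. Expanding into homogeneous parts in $\alpha$, we see that $\mathscr R(0)$ is a polynomial in $L$ of degree at most $10$. Its top term is $A(0)$ times the value at $\alpha=0$ of
\[
\sum_{\epsilon\text{ even}}\frac{e^{L\sum_j\epsilon_j\alpha_j}}{\prod_{i<j}(\epsilon_i\alpha_i+\epsilon_j\alpha_j)}=\frac1{2P(\alpha)}\sum_\pm\det\Big(\alpha_i^je^{L\alpha_i}\pm(-\alpha_i)^je^{-L\alpha_i}\Big)_{\substack{1\le i\le5\\0\le j\le4}}.
\]
The term with the minus sign is odd in each $\alpha_i$, so it vanishes at $0$. The other term has the value
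\[
2^4L^{10}\det\Big(\frac1{(2m-j)!}\Big)_{0\le m,j\le4}=2^4(2L)^{10}\,\frac{1!\,2!\,3!\,4!}{2!\,4!\,6!\,8!}=\frac{\log^{10}q}{302400}.
\]
By \eqref{schur}, the factor of $Z$ at $p$, for $\alpha=0$, is
\[
\sum_{j\ge0}\frac{s_{(j,j)}(1,1,1,1,1)}{p^j}=\frac{1+3/p+1/p^2}{(1-1/p)^7}.
\]
Multiplying by $(1-1/p)^{10}$ gives the stated Euler product for $A(0)$.
\end{proof}

\end{document}
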